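\documentclass{amsart}
\usepackage{amssymb,amsmath}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tors}{tors}
\DeclareMathOperator{\MW}{MW}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RR}{RR}
\DeclareMathOperator{\td}{td}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}

\begin{document}

\title[Lagrangian fibrations and symplectic automorphisms]{Lagrangian fibrations and symplectic automorphisms\\ on hyperk\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In each dimension $2n\geq 4$ the known hyperk\"ahler manifolds have only two Riemann--Roch polynomials. We show that there is no third one among the projective hyperk\"ahler manifolds, of arbitrary deformation type, with a nodal Lagrangian fibration over $\PP^n$ whose discriminant is irreducible and whose primitive polarization extends to the manifold. The proof uses a group of symplectic automorphisms given by torsion sections, which turns out to have order $1$ or $(n+1)^2$.
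\end{abstract}

\maketitle

\section{Introduction}

A symplectic automorphism of a compact hyperk\"ahler manifold is one that preserves the holomorphic $2$-form. In dimension two Nikulin \cite{Nik} found the fourteen finite abelian groups of such automorphisms. Garbagnati and Sarti \cite{GS} computed the corresponding invariant lattices, using the fact that twelve of these groups act by translations along the torsion sections of an elliptic fibration. On a K3 surface torsion sections exist only in special families. In higher dimension there is a further source of them: the fibers of a Lagrangian fibration carry a natural polarization, and if it is not principal its kernel is a distinguished finite subgroup of each smooth fiber. We use this subgroup to produce symplectic automorphisms on manifolds whose deformation type is not known in advance, and then use the automorphisms to compute invariants of these manifolds.

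A basic invariant of a hyperk\"ahler manifold $X$ of dimension $2n$ is its Riemann--Roch polynomial $\RR_X$, which expresses $\chi(X,L)$ in terms of the Beauville--Bogomolov square $q(L)$. For all the known deformation types it is one of
\[
\binom{T/2+n+1}{n},\qquad (n+1)\binom{T/2+n}{n}
\]
(cf.\ \cite{RO}), and a first step in any classification is to decide whether there are others. R\'ios Ortiz \cite{RO} and Debarre, Huybrechts, Macr\`i and Voisin \cite{DHMV} showed that one obtains the first polynomial if $X$ has a Lagrangian fibration and a divisor inducing a \emph{principal} polarization on the fibers. Their method is to observe that the direct image of this divisor is a line bundle on $\PP^n$. For other polarizations the direct image has higher rank, and a priori neither the rank nor the higher Chern classes are known.

Let $X$ be projective, $n\geq2$, and let $\pi:X\to\PP^n$ be a Lagrangian fibration. Denote by $\theta$ the primitive polarization of the fibers, by $(d_1,\dots,d_n)$ its type, by $K(\theta)$ its kernel, and put $d=d_1\cdots d_n$. Suppose that the discriminant is irreducible and that the general singular fiber is nodal (Definition \ref{def:nodal}). We prove first that $K(\theta)$ acts on $X$ by symplectic automorphisms which are trivial on $H^2(X,\Z)$ (Theorem \ref{thm:action}). Our main result, Theorem \ref{thm:main}, says that if moreover $\theta$ is induced by a line bundle on $X$, then there are only two possibilities:
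\[
\renewcommand{\arraystretch}{1.6}
\begin{array}{c|c|c|c}
d&\text{torsion sections}&\text{Fujiki constant}&\RR_X(T)\\ \hline
1&1&1&\binom{T/2+n+1}{n}\\
n+1&(n+1)^2&n+1&(n+1)\binom{T/2+n}{n}
\end{array}
\]
In both cases the lattice $H^2(X,\Z)$ is even and has a hyperbolic plane as a direct summand. So under these hypotheses any non-principal polarization forces the Fujiki constant and the Riemann--Roch polynomial of a generalized Kummer variety. If $b_2(X)\geq5$ it suffices that $\theta$ extend as a cohomology class. Reducible discriminants are also allowed, provided that all the vanishing cycles have the same divisibility.

For the four known deformation types the action of $K(\theta)$ was found by Kim \cite{Kim}, starting from the description of the automorphisms acting trivially on $H^2$ (cf.\ \cite{BNS}, \cite{MW}; for singular symplectic varieties see \cite{DO}). Theta groups of line bundles on hyperk\"ahler manifolds were studied by O'Grady \cite{OG}. The remark that transvections act trivially on a discriminant group is familiar from the theory of vanishing lattices \cite{Jan}, and hypotheses on the general singular fiber close to ours appear in Sawon's finiteness theorem \cite{Saw}. We do not prove that every hyperk\"ahler manifold deforms to one with a fibration as above, so we do not settle the question on Riemann--Roch polynomials in general. Nor do we determine the deformation type of $X$.

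Section \ref{basic} collects the known results that we need. In Section \ref{transl} we show when torsion sections give automorphisms, and in Section \ref{nodal} we construct these sections for nodal fibrations. Section \ref{full} computes $\RR_X$ in the presence of a group of translations of maximal order. The main theorem is proved in Section \ref{families} by a deformation argument. Section \ref{other} gives a weaker conclusion for the remaining nodal fibrations.

\section{Basic results}\label{basic}

Let $X$ be a hyperk\"ahler manifold of dimension $2n$, that is, a simply connected compact K\"ahler manifold with $H^0(X,\Omega^2_X)$ spanned by a symplectic form $\omega$. A line bundle on $X$ is determined by its first Chern class, and we use the same letter for both. The group $H^2(X,\Z)$ carries the Beauville--Bogomolov form $q$. This is an indivisible integral symmetric bilinear form of signature $(3,b_2-3)$, and we write $q(\alpha)=q(\alpha,\alpha)$. We use the following facts (cf.\ \cite{Huy}).
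\begin{itemize}
\item There is a number $c_X\in\Q_{>0}$, the Fujiki constant, such that $\int_X\alpha^{2n}=c_X\frac{(2n)!}{2^nn!}\,q(\alpha)^n$.
\item There is a polynomial $\RR_X\in\Q[T]$ of degree $n$ such that $\int_Xe^\alpha\td_X=\RR_X(q(\alpha))$. It has constant term $n+1$ and leading coefficient $c_X/(2^nn!)$. By the index theorem $\RR_X(q(\alpha))\in\Z$ for every $\alpha\in H^2(X,\Z)$.
\item The kernel $\Aut_0(X)$ of the action of $\Aut(X)$ on $H^2(X,\Z)$ is finite.
\item The period map is a local isomorphism on the Kuranishi space of $X$, and $X$ is projective if it has a line bundle of positive square.
\end{itemize}

\begin{theorem}\label{thm:jiang}
{\rm i) \cite{Jia}} All the coefficients of $\RR_X$ are positive. If $n\geq2$, then $0<\int_X\td_X^{1/2}<1$.

{\rm ii) \cite{NW}} There is a multiple $\lambda$ of $q$ such that $\int_Xe^\alpha\td_X^{1/2}=(1+\lambda(\alpha))^n\int_X\td_X^{1/2}$ for all $\alpha\in H^2(X,\Q)$.
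\end{theorem}

By a \textbf{Lagrangian fibration} we mean a surjective morphism $\pi:X\to\PP^n$ with connected fibers. We put $M=\pi^*\mathcal O(1)$, so that $q(M)=0$, and we denote by $F$ a smooth fiber.

\begin{theorem}[\cite{Mat1}, \cite{Mat2}, \cite{Voi}]\label{thm:mats}
{\rm i)} The morphism $\pi$ is equidimensional, hence flat. Its smooth fibers are Lagrangian abelian varieties.

{\rm ii)} The kernel of $H^2(X,\Q)\to H^2(F,\Q)$ is $M^\perp$, and the image is spanned by an ample class.

{\rm iii)} Over the hypersurface of the Kuranishi space where $M$ remains of type $(1,1)$, the fibration $\pi$ extends to a family of Lagrangian fibrations.
\end{theorem}

\begin{defi}
The \textbf{polarization} of $\pi$ is the primitive ample class $\theta\in H^2(F,\Z)$ spanning the image of $H^2(X,\Q)$.
\end{defi}

We regard $\theta$ as an alternating form on $\Lambda=H_1(F,\Z)$. It is invariant under monodromy. Let $(d_1,\dots,d_n)$, with $d_1=1$, be its type and let $\Lambda^\vee\subset\Lambda\otimes\Q$ be the dual lattice with respect to $\theta$. We put
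\[
d=d_1\cdots d_n,\qquad K(\theta)=\Lambda^\vee/\Lambda\simeq\bigoplus_i(\Z/d_i\Z)^2 .
\]
Suppose that $L\in H^2(X,\Z)$ restricts to $s\theta$ with $s>0$. Comparing $L$ with a K\"ahler class we see that $q(L,M)>0$. The coefficient of $j^n$ in $\int_X(L+jM)^{2n}$ gives
\begin{equation}\label{eq:fujiki}
c_X\,q(L,M)^n=s^nd .
\end{equation}

Finally we recall the theory of theta groups. A representation of a central extension by $\C^*$ has \emph{weight one} if $\C^*$ acts by scalar multiplication.

\begin{theorem}[{\cite[\S1]{Mum}}]\label{thm:mumford}
{\rm i)} Let $L$ be an ample line bundle on an abelian variety and $\delta=h^0(L)$. The translations preserving $L$ form a group $K(L)$ of order $\delta^2$. Their lifts to $L$ form a central extension of $K(L)$ by $\C^*$. Its commutator pairing is $\exp(\pm2\pi i\,c_1(L)(x,y))$, and is nondegenerate.

{\rm ii)} A central extension by $\C^*$ of an abelian group of order $\delta^2$ with nondegenerate commutator pairing has a unique irreducible representation $V$ of weight one. It has dimension $\delta$, and every representation of weight one is a sum of copies of $V$.
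\end{theorem}

\section{Lagrangian fibrations and symplectic automorphisms}\label{transl}

From now on $X$ is projective. Let $B\subset\PP^n$ be the set of regular values of $\pi$ and let $X_B=\pi^{-1}(B)$. Then $X_B\to B$ is a torsor under its relative Albanese scheme $P\to B$. We call the group of sections of $P$ the \textbf{Mordell--Weil group} $\MW(\pi)$; we do not assume that $\pi$ itself has a section. The torsion subgroup $\tors(\MW(\pi))$ is the group of monodromy invariant elements of $\Lambda\otimes\Q/\Z$. We compare it with the finite group
\[
G_\pi=\{g\in\Aut_0(X)\ |\ \pi\circ g=\pi\},
\]
whose elements are symplectic.

\begin{lemma}\label{lem:transl}
Let $G$ be a finite group of symplectic automorphisms of $X$ with $\pi\circ g=\pi$ for all $g\in G$. Then $G$ acts faithfully and by translations on every smooth fiber. In particular $G_\pi\subset\tors(\MW(\pi))$.
\end{lemma}

\begin{proof}
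The form $\omega$ identifies $\Omega^1_F$ equivariantly with the normal bundle of $F$, which is pulled back from the base. So $G$ acts trivially on $H^0(F,\Omega^1_F)$, and hence by translations on $F$. If $g$ fixes $F$ pointwise, its differential at a point of $F$ is unipotent and of finite order. It is then the identity, and so is $g$.
\end{proof}

\begin{prop}\label{prop:regular}
Suppose that $\pi^*D$ is a prime divisor for every prime divisor $D\subset\PP^n$. Then $G_\pi=\tors(\MW(\pi))$.
\end{prop}

\begin{proof}
Translation by a torsion section is an automorphism of $X_B$ of finite order, so it defines a birational map $g$ of $X$. Since $K_X$ is trivial, $g$ is an isomorphism in codimension one. It therefore acts on $H^2(X,\Q)$, compatibly with the restriction to $X_B$, and it fixes $M$.

The kernel of $H^2(X,\Q)\to H^2(X_B,\Q)$ is spanned by the divisorial components of $X\setminus X_B$. Since $\pi$ is equidimensional, each of them maps onto a prime divisor $D$, and so equals $\pi^*D$. Thus the kernel is contained in $\Q M$. On the other hand $g$ acts trivially on $B$ and on the local systems $R^i\pi_*\Q|_B$. By the Leray spectral sequence it acts unipotently on $H^2(X_B,\Q)$. So $g^*$ is unipotent on $H^2(X,\Q)$, and having finite order it is the identity. In particular $g$ preserves an ample line bundle. It then acts on the ring of sections of that bundle, and is biregular.
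\end{proof}

\section{Fibrations with nodal fibers}\label{nodal}

The \textbf{discriminant} $\Delta=\Delta_1\cup\dots\cup\Delta_m$ is the union of the divisorial components of $\PP^n\setminus B$. Let $T_i$ be the monodromy on $\Lambda$ of a meridian of $\Delta_i$. Since $\PP^n$ is simply connected, the conjugates of the $T_i$ generate the monodromy group.

\begin{defi}\label{def:nodal}
The fibration $\pi$ is \textbf{nodal} if, for each $i$, the divisor $\pi^*\Delta_i$ is reduced and irreducible and $\rank(T_i-1)=1$. In this case let $v_i\in\Lambda$ be a primitive vector spanning the image of $T_i-1$ over $\Q$. The \textbf{vanishing cycles} are the images of the $v_i$ under monodromy. Define $k_i>0$ by $\theta(v_i,\Lambda)=k_i\Z$. A nodal fibration is \textbf{simply laced} if $k_1=\dots=k_m$.
\end{defi}

The fibration is nodal if the general fiber over each $\Delta_i$ is the analogue of a fiber of type $I_1$: a reduced variety obtained from a $\PP^1$-bundle over an abelian variety by gluing two disjoint sections. A nodal fibration with irreducible discriminant is simply laced. Every nodal fibration satisfies the hypothesis of Proposition \ref{prop:regular}, because $\pi$ is flat and its general fiber over a prime divisor not contained in $\Delta$ is smooth and connected.

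The following lemma is essentially known; as we recall it, it is due to Kamenova and Verbitsky. We include a proof.

\begin{lemma}\label{lem:prim}
If $\pi$ is nodal, then $M$ is primitive in $H^2(X,\Z)$.
\end{lemma}

\begin{proof}
Suppose that $M=pN$ with $p>1$. Then $N$ is a line bundle and its restriction to $F$ is torsion. The cyclic cover $Y\to X$ of degree $p$ branched along a general member of $|M|$ is smooth, and $N=K_X\otimes N$ is a direct summand of the direct image of $K_Y$. The higher direct images of the canonical sheaf of a smooth projective variety under a surjective morphism are torsion free \cite[Theorem 2.1]{Kol}. Hence all the sheaves $R^i\pi_*N$ are torsion free. They are not all zero, because $\chi(N)=\RR_X(0)=n+1$.

A nontrivial torsion line bundle on an abelian variety has no cohomology, so $N$ is trivial on the general fiber and $\pi_*N\neq0$. For $j$ large $N+jM$ is therefore the class of an effective divisor which does not meet the general fiber. Each component of this divisor has the form $\pi^*D$. So $N\in\Z M$, which is absurd.
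\end{proof}

\begin{prop}\label{prop:generate}
If $\pi$ is nodal, then the vanishing cycles generate $\Lambda$. In particular $\gcd(k_1,\dots,k_m)=1$.
\end{prop}

\begin{proof}
By generic smoothness, and since $\pi^*\Delta$ is reduced, there is a closed algebraic subset $Z\subset\PP^n\setminus B$ of codimension at least two in $\PP^n$ such that every critical value $b\notin Z$ has the following properties: it is a smooth point of $\Delta$; the map $\pi$ is a submersion at some point of $\pi^{-1}(b)$; and a small disc $C$ through $b$ transversal to $\Delta$ has smooth preimage $X_C$.

Fix such $b$ and $C$, and take $F$ over a point of $C\setminus\{b\}$. Let $T$ be the local monodromy and $v$ the corresponding vanishing cycle. Consider
\[
\rho:\Lambda\longrightarrow H_1(X_C,\Z).
\]
The group $\pi_1(X_C)$ is generated by $\pi_1(F)$ and any lift of a loop around $b$. A local section of $\pi$ gives a contractible lift, so $\rho$ is surjective. By the local invariant cycle theorem \cite[Corollaire 6.2.9]{BBD}, the image of $H^1(X_C,\Q)$ in $H^1(F,\Q)$ is the space of $T$-invariants. Dually, $\ker(\rho)\otimes\Q=\Q v$. Since $v$ is primitive, $\ker(\rho)\subset\Z v$. Let $p$ be a prime. It follows that the stalk
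\[
(R^1\pi_*\Z/p\Z)_b=\Hom(H_1(X_C,\Z),\Z/p\Z)
\]
injects into $\Hom(\Lambda,\Z/p\Z)$, and that its image contains all the characters vanishing on $v$.

Suppose now that the vanishing cycles do not generate $\Lambda$. Then for some prime $p$ there is a nonzero character $\psi:\Lamb da\to\Z/p\Z$ vanishing on all of them. It is invariant under all the conjugates of the $T_i$, so it is a section of $R^1\pi_*\Z/p\Z$ over $B$. By the description of the stalks it extends uniquely to a section over $B'=\PP^n\setminus Z$. For $X'=\pi^{-1}(B')$ the Leray spectral sequence gives the exact sequence
\[
H^1(X',\Z/p\Z)\to H^0(B',R^1\pi_*\Z/p\Z)\to H^2(B',\Z/p\Z)\to H^2(X',\Z/p\Z).
\]
The complements of $B'$ and of $X'$ have codimension at least two, so in degrees at most two they have the cohomology of $\PP^n$ and of $X$. Hence the first group is zero, and the third is $\Z/p\Z$, generated by the hyperplane class. As $\psi\neq0$, the last map vanishes. This means that $p$ divides $M$, contrary to Lemma \ref{lem:prim}.

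Finally, $\gcd(k_1,\dots,k_m)$ divides $\theta(v,x)$ for every vanishing cycle $v$ and every $x\in\Lambda$. So it divides the primitive form $\theta$.
\end{proof}

\begin{theorem}\label{thm:action}
Let $\pi$ be nodal. If the prime $p$ divides none of the $k_i$, then the $p$-primary part of $K(\theta)$ is contained in $G_\pi$. If $\pi$ is simply laced, for instance if $\Delta$ is irreducible, then the whole group $K(\theta)$ acts faithfully on $X$ by symplectic automorphisms which are trivial on $H^2(X,\Z)$.
\end{theorem}

\begin{proof}
Write $T_i(x)=x+\ell(x)v_i$ with $\ell\in\Hom(\Lambda,\Z)$. The invariance of $\theta$ reads $\ell(x)\theta(v_i,y)=\ell(y)\theta(v_i,x)$. So $\ell=c\,\theta(v_i,-)$ for some $c\in\Q$, and $ck_i\in\Z$ because $\ell$ is integral. For $x\in\Lambda^\vee$ we obtain
\[
k_i(T_i(x)-x)=ck_i\,\theta(v_i,x)\,v_i\in\Lambda .
\]
Thus $T_i$ and its conjugates act trivially on the $p$-primary part of $K(\theta)$ when $p\nmid k_i$. If this holds for all $i$, that subgroup lies in $\tors(\MW(\pi))$, which equals $G_\pi$ by Proposition \ref{prop:regular}. If $\pi$ is simply laced, then all the $k_i$ are $1$ by Proposition \ref{prop:generate}, so this applies to every prime.
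\end{proof}

\begin{rem}
In particular, if $\Aut(X)$ acts faithfully on $H^2(X,\Z)$, as it does for a K3 surface, then every simply laced fibration on $X$ is principally polarized.
\end{rem}

\section{Groups of translations of maximal order}\label{full}

In this section we make no assumption on the singular fibers. We begin with an elementary lemma.

\begin{lemma}\label{lem:arith}
Let $n\geq2$ and $\delta\geq1$ be integers, and let $r>-1$ be a rational number with
\[
\delta\,(r+1)(r+2)\cdots(r+n)=(n+1)!\,.
\]
Then either $(\delta,r)$ is $(1,1)$ or $(n+1,0)$, or else $n=2$ and $(\delta,r)$ is $(8,-\frac12)$ or $(25,-\frac45)$.
\end{lemma}

\begin{proof}
If $r$ is an integer, the equation $\delta\binom{r+n}{n}=n+1$ forces $r\in\{0,1\}$. Otherwise write $r+1=w/b$ in lowest terms, with $w\geq1$ and $b\geq2$. The integer
\[
W=w(w+b)\cdots(w+(n-1)b)
\]
is prime to $b$ and satisfies $\delta W=(n+1)!\,b^n$. So $W$ divides $(n+1)!$. We have $W\geq1\cdot3\cdots(2n-1)$, and this exceeds $(n+1)!$ for $n\geq5$. For $n=4$ the only value $W\leq120$ is $105$, and for $n=3$ the only value $W\leq24$ is $15$. Neither divides $(n+1)!$. For $n=2$ the condition $w(w+b)\mid6$ gives $(w,b)=(1,2)$ or $(1,5)$, which are the last two solutions.
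\end{proof}

\begin{prop}\label{prop:full}
Let $n\geq2$ and let $G$ be a finite group of symplectic automorphisms of $X$ with $\pi\circ g=\pi$ for all $g\in G$. Let $L$ be a $\pi$-ample line bundle with $g^*L\simeq L$ for all $g\in G$, and put $\delta=h^0(F,L|_F)$. Then $|G|\leq\delta^2$. If equality holds, then $q$ is even, $q(L,M)=1$, $c_X=\delta$ and
\[
\RR_X(T)=\delta\binom{T/2+r+n}{n},\qquad\text{with }(\delta,r)=(1,1)\text{ or }(n+1,0).
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:transl} the group $G$ embeds in $K(L|_F)$, which has order $\delta^2$. This gives the inequality. Suppose that $|G|=\delta^2$ and put $e=q(L,M)>0$.

\textit{Step 1: $\pi_*L$ is a sum of copies of one line bundle.} Since $K_X$ is trivial and $L$ is $\pi$-ample, the relative Kodaira vanishing theorem gives $R^i\pi_*L=0$ for $i>0$. As $\pi$ is flat, $E=\pi_*L$ is locally free of rank $\delta$. The lifts to $L$ of the elements of $G$ form a central extension $\mathcal G$ of $G$ by $\C^*$. Restriction to $F$ identifies $\mathcal G$ with the theta group of $L|_F$. Let $V$ be its irreducible representation of weight one (Theorem \ref{thm:mumford}).

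The group $G$ acts trivially on the base. So $\mathcal G$ acts $\mathcal O_{\PP^n}$-linearly on $E$, with weight one, and
\[
E\simeq V\otimes\mathcal N,\qquad\mathcal N=\mathcal{H}om_{\mathcal G}(V\otimes\mathcal O_{\PP^n},E).
\]
The sheaf $\mathcal N$ is a direct summand of $E$, so it is locally free. It has rank one because $\dim V=\delta$. Therefore $E\simeq\mathcal O(a)^{\oplus\delta}$ for some $a\in\Z$.

\textit{Step 2: the shape of $\RR_X$.} For all $j\in\Z$ we have
\[
\RR_X(q(L)+2je)=\chi(X,L+jM)=\chi(\PP^n,E(j))=\delta\binom{a+j+n}{n}.
\]
Setting $r=a-q(L)/(2e)\in\Q$, we obtain the identity of polynomials in $t$
\begin{equation}\label{eq:RR}
\RR_X(2et)=\frac{\delta}{n!}\,(t+r+1)(t+r+2)\cdots(t+r+n).
\end{equation}
By Theorem \ref{thm:jiang} the left hand side has no root $t\geq0$, so $r>-1$. Since $\RR_X(0)=n+1$, the pair $(\delta,r)$ is one of those in Lemma \ref{lem:arith}.

\textit{Step 3: the two exceptional solutions do not occur.} Let $n=2$ and $A=\int_X\td_X^{1/2}$. Take a class $\alpha$ with $q(\alpha)=2et\neq0$. The terms of degree four and two in $\alpha$ in \eqref{eq:RR} give
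\[
\int_X\alpha^4=12\,\delta t^2,\qquad\int_Xc_2(X)\alpha^2=12\,\delta(2r+3)t .
\]
In the same way Theorem \ref{thm:jiang} ii) gives $\int_X\alpha^4=24\lambda(\alpha)^2A$ and $\int_Xc_2(X)\alpha^2=96\lambda(\alpha)A$. Eliminating $\lambda(\alpha)$ we find
\[
A=\delta(2r+3)^2/32 .
\]
For $(8,-\frac12)$ and $(25,-\frac45)$ this is $1$ and $\frac{49}{32}$ respectively, whereas $A<1$. Hence $(\delta,r)$ is $(1,1)$ or $(n+1,0)$ for every $n\geq2$.

\textit{Step 4: the lattice.} Let $\alpha\in H^2(X,\Z)$ and write $q(\alpha)/(2e)=u/b$ in lowest terms, with $b>0$. By \eqref{eq:RR} the number
\[
\frac{\delta}{n!\,b^n}\prod_{i=1}^n\bigl(u+(r+i)b\bigr)
\]
is an integer. The product is prime to $b$, so $b^n$ divides $\delta$. But $\delta\leq n+1<2^n$, and therefore $b=1$. So $q(\alpha)\in2e\Z$ for all $\alpha$, which implies $q(\alpha,\beta)\in e\Z$ for all $\alpha,\beta$. Since $q$ is indivisible, $e=1$ and $q$ is even. Now \eqref{eq:RR} is the formula in the statement, and its leading coefficient gives $c_X=\delta$.
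\end{proof}

\begin{rem}
For $n=1$ the equation of Lemma \ref{lem:arith} has a rational solution for every $\delta$. So the argument puts no restriction on the groups $(\Z/\delta\Z)^2$, $\delta=2,3,4$, of \cite{GS}. The conclusion is special to dimension at least four.
\end{rem}

\section{Families of hyperk\"ahler manifolds with a Lagrangian fibration}\label{families}

To combine Theorem \ref{thm:action} with Proposition \ref{prop:full} we need a line bundle inducing $\theta$ which is ample on all the fibers, including the singular ones. We obtain it after a small deformation.

\begin{defi}
We say that $\theta$ \textbf{extends to $X$} if it is the restriction of the class of a line bundle on $X$, or if $b_2(X)\geq5$ and it is the restriction of a class in $H^2(X,\Z)$.
\end{defi}

\begin{lemma}\label{lem:deform}
Suppose that $\theta$ extends to $X$. Then there is a small deformation $\pi':X'\to\PP^n$ of $\pi$, with $X'$ projective, such that $G_\pi$ embeds in $G_{\pi'}$ and the polarization of $\pi'$ is induced by a $\pi'$-ample line bundle.
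\end{lemma}

\begin{proof}
Let $S$ be the hypersurface of Theorem \ref{thm:mats} iii), which we shrink when necessary. The finite group $G_\pi$ acts on the Kuranishi family. It acts trivially on the base, because the period map is locally injective. So it acts faithfully on every $X_s$, $s\in S$, and trivially on $H^2(X_s,\Z)$. The induced actions on the spaces $\PP(H^0(X_s,M))\simeq\PP^n$ vary continuously and are trivial at the origin. They are therefore trivial near the origin, since $G_\pi$ is finite. Hence $G_\pi\subset G_{\pi_s}$ for all $s\in S$.

Let $L\in H^2(X,\Z)$ restrict to $\theta$. By Theorem \ref{thm:mats} ii) so does $L+x$, for every integral $x\in M^\perp$. We claim that one of these classes $L'$ has type $(1,1)$ at some point of $S$. This is clear if $L$ is a line bundle, so assume $b_2(X)\geq5$.

The period $\sigma$ of a point of $S$ defines a positive plane in $(M^\perp\otimes\R)/\R M$. This space is nondegenerate of dimension at least three, and the planes so obtained form an open set. Choose $\sigma$ whose plane contains no nonzero rational vector. Then no nonzero real linear form on $\C$ takes integer values on the subgroup $\{q(\sigma,x)\ |\ x\in M^\perp\cap H^2(X,\Z)\}$, so this subgroup is dense in $\C$. For small $\tau\in\C$ the vector $\sigma+\tau M$ is again the period of a point of $S$, and
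\[
q(\sigma+\tau M,L+x)=q(\sigma,L)+q(\sigma,x)+\tau\,q(L,M).
\]
By density this vanishes for a suitable $x$ and a suitable small $\tau$, which proves the claim.

Let $X'$ be very general among the $X_s$ on which $L'$ has type $(1,1)$. Then $NS(X')\otimes\Q$ is spanned by $L'$ and $M$ (for $b_2=4$ this is automatic). The manifold $X'$ is projective, because $q(L'+jM)>0$ for large $j$. An ample class on $X'$ has the form $\beta L'+\gamma M$, and $\beta>0$ because it is ample on the smooth fibers. So $L'$ is $\pi'$-ample.
\end{proof}

\begin{theorem}\label{thm:main}
Let $X$ be a projective hyperk\"ahler manifold of dimension $2n\geq4$. Let $\pi:X\to\PP^n$ be a simply laced Lagrangian fibration, for instance a nodal one with irreducible discriminant, whose polarization $\theta$ extends to $X$. Then one of the following holds:

{\rm i)} $d=1$ and $\RR_X(T)=\binom{T/2+n+1}{n}$;

{\rm ii)} $d=n+1$ and $\RR_X(T)=(n+1)\binom{T/2+n}{n}$.

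\noindent In both cases $c_X=d$, the lattice $H^2(X,\Z)$ is even, and $M$ lies in a hyperbolic plane $U$ which is an orthogonal direct summand. Moreover
\[
\tors(\MW(\pi))=G_\pi=K(\theta).
\]
\end{theorem}

\begin{proof}
By Theorem \ref{thm:action} we have $K(\theta)\subset G_\pi$, so $|G_\pi|\geq d^2$. Take $X'$ and the $\pi'$-ample line bundle $L'$ given by Lemma \ref{lem:deform}. The group $G_\pi$ preserves $L'$, since it acts trivially on $H^2(X',\Z)$. So Proposition \ref{prop:full} applies to $(X',G_\pi,L')$ with $\delta=d$. It gives $|G_\pi|\leq d^2$. Hence $G_\pi=K(\theta)$ and we are in the case of equality.

The assertions on $d$, $\RR_X$, $c_X$ and $q$ follow, because these are invariant under deformation. Since $q(M)=0$, $q(L',M)=1$ and $q(L')$ is even, the classes $L'$ and $M$ span a copy of $U$. It is unimodular and therefore an orthogonal summand. Finally $\tors(\MW(\pi))=G_\pi$ by Proposition \ref{prop:regular}.
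\end{proof}

\begin{rem}
Beckmann and Song \cite{BS} showed that $b_2(X)\leq n+17+\frac{12}{n+1}$ if $\RR_X$ is the first of the two polynomials, and that $b_2(X)\leq n+5$ if it is the second. So the manifolds of Theorem \ref{thm:main} satisfy these bounds. In particular, if $b_2(X)>n+5$, then $\theta$ is principal.
\end{rem}

\begin{rem}
The model for case i) is the compactified Jacobian of a linear system $|H|$ of curves of genus $n$ on a K3 surface with Picard group $\Z H$. The model for case ii) is the fibration of Debarre \cite{Deb}, associated with a polarization $H$ of type $(1,n+1)$ on a general abelian surface; its fibers have type $(1,\dots,1,n+1)$. When $H$ is very ample, the discriminant is in both cases the dual variety of the surface, which is irreducible.
\end{rem}

\section{Other cases}\label{other}

We now consider an arbitrary nodal fibration, which need not be simply laced and whose polarization need not extend. Since $X$ is projective, some multiple $s\theta$ with $s>0$ is induced by a line bundle. The automorphisms of Theorem \ref{thm:action} still restrict the type of $\theta$. We denote by $\nu_p$ the $p$-adic valuation.

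\begin{prop}\label{prop:div}
Let $\pi$ be nodal and let $L$ be a line bundle on $X$ restricting to $s\theta$, $s>0$. Then $\nu_p(d)\leq\nu_p(n+1)$ for every prime $p\geq5$ which does not divide $sk_1\cdots k_m$.
\end{prop}

\begin{proof}
Put $a=\nu_p(d)$. The $p$-primary part $K_p$ of $K(\theta)$ has order $p^{2a}$ and lies in $G_\pi$. Let $u\in\{1,2\}$ and $j\in\Z$. The lifts of $K_p$ to the line bundle $uL+jM$ form a central extension by $\C^*$. Restricting to $F$ we see that its commutator pairing is the $us$-th power of that of $\theta$. This is nondegenerate on $K_p$, because $p\nmid us$. The extension acts with weight one on the cohomology groups of $uL+jM$. By Theorem \ref{thm:mumford} ii), $p^a$ divides $\chi(uL+jM)$.

Put $e=q(L,M)$, $t_0=q(L)/(2e)$ and
\[
f(y)=p^{-a}\RR_X\bigl(2e(t_0+y)\bigr).
\]
Then $f(j)=p^{-a}\chi(L+jM)$ is an integer for all $j\in\Z$. So $f(y)=\sum_{i=0}^nb_i\binom yi$ with $b_i\in\Z$. By \eqref{eq:fujiki} we have $b_n=s^nd/p^a$, which is prime to $p$. If $y\in\Q$ and $\nu_p(y)<0$, the numbers $\nu_p\binom yi=i\,\nu_p(y)-\nu_p(i!)$ are strictly decreasing in $i$, and so $\nu_p(f(y))<0$. On the other hand $f(3t_0)=p^{-a}\chi(2L)$ is an integer. As $p\neq3$ it follows that $\nu_p(t_0)\geq0$. Hence $f(-t_0)=(n+1)/p^a$ has nonnegative $p$-adic valuation.
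\end{proof}

\begin{rem}
Suppose that $\pi$ has a rational section. Its generic fiber is then an abelian variety. The pull-back of the Poincar\'e bundle along the graph of the polarization has class $2\theta$, and it extends to a line bundle on $X$. So we can take $s=2$. It follows that for every nodal fibration with irreducible discriminant and a rational section, the part of $d_1\cdots d_n$ prime to $6$ divides $n+1$.
\end{rem}

\end{document}
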